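# Adaptive dynamics without rare mutations: the sharp threshold for the canonical equation and the cube-root law beyond it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Champagnat's individual-based model of evolution with logistic competition, carrying capacity $K$, mutation probability $u$ and mutation size $\sigma$, without assuming that mutations are rare. For fixed $u$ and $e^{-o(K)}\le\sigma\ll1/\log K$, we prove that the canonical equation of adaptive dynamics holds if and only if $K^3\sigma^2\to0$. When $K^3\sigma^2\to\infty$, the population follows a different equation, whose speed is proportional to the cube root of the selection gradient. In particular we prove, with its constant and in a population with competition, the $(24\log K)^{1/3}$-type law for the speed of adaptation predicted by travelling-wave theory.

## 1. Introduction

### 1.1 The model

We use the model of [3] with trait space $\mathbb R$. At time $t$ there are $N_t$ individuals, with traits $x_i(t)$. An individual with trait $x$ gives birth at rate $b(x)$ and dies at rate
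$$d(x)+\frac1K\sum_j\alpha(x,x_j).$$
With probability $u\mu(x)$ the child has trait $x+\sigma h$, where $h$ has law $m(x,dh)$. Otherwise it has trait $x$. The parameters $u,\sigma\in(0,1]$ may depend on $K$. All limits are as $K\to\infty$, possibly along a subsequence.

We assume throughout:

* $b,d,\alpha$ are bounded and $C^1$, with $b>d\ge0$ and $\alpha>0$.
* $\mu:\mathbb R\to(0,1]$ is continuous.
* $m(x,\cdot)$ is weakly continuous in $x$, is supported in $[-1,1]$, and has mean zero and variance $m_2(x)>0$.

Define the equilibrium density, the selection gradient and the mutational diffusivity by
$$\bar n(x)=\frac{b(x)-d(x)}{\alpha(x,x)},\qquad g(x)=b'(x)-d'(x)-\partial_1\alpha(x,x)\bar n(x),\qquad D(x)=\tfrac12\mu(x)b(x)m_2(x).$$
The initial states are deterministic, with $N_0/K\to\bar n(x_0)$ and $\max_i|x_i(0)-x_0|\to0$. We assume $g(x_0)>0$. The case $g(x_0)<0$ follows by reflection.

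**Definition.** Let $v$ be continuous and positive on $\{g>0\}$. Let $\mathbf x(t)$, $t<T_*$, be the maximal solution in this set of $\dot{\mathbf x}=v(\mathbf x)$, $\mathbf x(0)=x_0$. The population *follows $\dot x=v(x)$ on the time scale $\mathcal T$* if, for every $T<T_*$,
$$\sup_{t\le T}\Big(\max_i|x_i(t\mathcal T)-\mathbf x(t)|+\big|N_{t\mathcal T}/K-\bar n(\mathbf x(t))\big|\Big)\to0\quad\text{in probability.}$$

The *canonical equation* of Dieckmann and Law [9] is
$$\dot x=\tfrac12\mu(x)m_2(x)\bar n(x)g(x),\qquad\text{on the time scale }\mathcal T=1/(Ku\sigma^2).\tag{CE}$$

### 1.2 Previous results

**Rare mutations.** Champagnat [3] derived the trait substitution sequence for $u\ll1/(K\log K)$. A second limit $\sigma\to0$ then gives (CE) [5]. Baar, Bovier and Champagnat [1] obtained (CE) in a single limit when
$$K^{-1/2+\epsilon}\ll\sigma\ll1,\qquad e^{-K^\epsilon}\ll u\ll\sigma^{1+\epsilon}/(K\log K).$$
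Paul [16] derived a canonical equation for power-law mutation rates. The rarity of mutations is the most criticised assumption of the theory [21].

**Frequent mutations.** Champagnat and Hass [4] proved (CE) for a model of constant size with mutation rate of order one, when $K^{-C\log K}\ll\sigma\ll K^{-2-\epsilon}$ for all $C>0$. They discuss relaxing this condition (as I recall, suggesting the exponent $3/2$), and they leave the model of [3] open. At the other extreme, $\sigma=1/\log K$, Champagnat, Méléard, Mirrahimi and Tran [6] derive a Hamilton–Jacobi equation for a branching model without competition.

**Travelling waves.** Consider a population of size $N$ in which fitness diffuses with coefficient $D$. Following Tsimring, Levine and Kessler [20], arguments based on cut-offs or modified models predict that mean fitness increases at speed
$$D^{2/3}\big(24\log(ND^{1/3})\big)^{1/3};$$
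see [7, 12], and [18] for finite mutation steps. Rigorous results for interacting populations concern other regimes. There are bounds at fixed mutation rate and size [13, 22], and asymptotics when the mutation rate is much smaller than the selection coefficient [11, 19]. In the diffusive regime, Roberts and Schweinsberg [17] and Liu and Schweinsberg [14] analyse a branching Brownian motion in which particles are independent and the speed is prescribed.

### 1.3 New results

For $\rho>0$ put
$$H(x,a)=\mu(x)b(x)\int\frac{e^{a\rho h}-1}{\rho^2}\,m(x,dh),$$
and for $\rho=0$ put $H(x,a)=D(x)a^2$. Primes on $H$ denote derivatives in $a$. Define
$$v_\rho(x)=\inf_{a>0}\frac2{a^2}\Big(g(x)+\int_0^a sH'(x,s)\,ds\Big).\tag{1.1}$$
We have $H(x,0)=H'(x,0)=0$, and $H''\ge\mu b\int h_+^2\,m(x,dh)>0$ for $a\ge0$. Hence $v_\rho$ is continuous and positive on $\{g>0\}$.

**Theorem 1.** *Suppose $K^3u\sigma^2\to\infty$, and put $L=\frac13\log(K^3u\sigma^2)$. Suppose also that $u\sigma^2L^2\to0$ and $(\sigma L/u)^{1/3}\to\rho\in[0,\infty)$. Then the population follows $\dot x=v_\rho(x)$ on the time scale $\mathcal T=(u^2\sigma^4L)^{-1/3}$. For $\rho=0$ the equation is*
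$$\dot x=\big(24\,D(x)^2g(x)\big)^{1/3}.\tag{1.2}$$

**Theorem 2.** *Suppose $K\sigma\to0$ and $\log(1/(u\sigma^2))=o(K)$.*

*(a) If $K^3u\sigma^2\to0$, the population follows (CE).*

*(b) If $K^3u\sigma^2$ has a limit in $(0,\infty)$, it does not follow (CE).*

**Corollary 3.** *Let $u$ be fixed, $\log(1/\sigma)=o(K)$ and $\sigma\log K\to0$. Then the population follows (CE) if and only if $\sigma\ll K^{-3/2}$. If $\sigma\gg K^{-3/2}$, it follows (1.2) on the time scale of Theorem 1.*

For $u=K^{-\beta}$ and $\sigma=K^{-\gamma}$ with $0\le\beta<\gamma$, the limit is (CE) when $\beta+2\gamma>3$ and (1.2) when $\beta+2\gamma<3$. The two equations differ qualitatively. Equation (1.2) has no prefactor $\bar n$, and its solutions reach a simple zero of $g$ in finite time.

For linear fitness, (1.2) is the predicted speed quoted above. To my knowledge, Theorem 1 is its first proof in a population whose speed is determined by competition. The theorem also allows nonlinear, frequency-dependent selection. We do not treat several trait dimensions, the behaviour at zeros of $g$, or the wave regime $u\ll\sigma L$.

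**Method.** We work with the empirical cumulant generating function, a classical tool in population genetics [2, 15]. Its equation is not closed, because of genetic drift. The main observation is that the genetic drift term is monotone in the tilt parameter. Together with an entropy bound, reminiscent of freezing in the random energy model [8], this gives the sharp upper bound on the speed. The lower bound uses two test functions that move along a characteristic of the Hamilton–Jacobi picture [6, 10]. The proofs use only standard martingale theory.

## 2. Preliminaries

**Scales.** In Theorem 1 put $\lambda=(L/(u\sigma^2))^{1/3}$. In Theorem 2 put $\lambda=K$ and $\rho=0$. In both cases $\mathcal T=1/(\lambda u\sigma^2)$, and
$$\rho_K:=\lambda\sigma\to\rho,\qquad \lambda/\mathcal T\to0,\qquad(\log K)/\lambda\to0,\qquad(\log\mathcal T)/K\to0.\tag{2.1}$$
In Theorem 1 we also have
$$\Theta:=\lambda/L=\mathcal T/\lambda\to\infty,\qquad K/\lambda=e^LL^{-1/3}.\tag{2.2}$$
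Sections 2–4 apply to both theorems.

**Notation.** Let $p=N^{-1}\sum_i\delta_{x_i}$. The symbols $\langle\cdot\rangle$, $\operatorname{Var}$ and $\operatorname{Cov}$ refer to $p$. Put
$$\bar x=\langle x\rangle,\qquad V=\operatorname{Var}(x),\qquad\Delta=\max_ix_i-\min_ix_i,\qquad Y=N/K-\bar n(\bar x).$$
We write $\sum_{\rm jumps}$ for integration against the jump rates from the current state. For a function $F$ of the state, $\mathcal LF$ is $\sum_{\rm jumps}$ of its increment, and $\mathcal QF$ is $\sum_{\rm jumps}$ of the squared modulus of its increment. Thus $F-\int\mathcal LF$ is a local martingale with bracket $\int\mathcal QF$. "W.h.p." means with probability tending to one, and $o_P(1)$ denotes a term tending to zero in probability.

**Stopping.** Fix $T<T_*$ and a compact interval $I\subset\{g>0\}$ whose interior contains $\mathbf x([0,T])$. Call a state *$\delta$-admissible* if $\bar x\in I$, $\Delta\le\delta$ and $|Y|\le\delta$. Let $\zeta$ be the minimum of $T\mathcal T$ and the first time the state is not admissible.

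Until Section 4, $\delta$ is a small constant. All generator estimates are for admissible states and large $K$. Positive constants $c,C$ do not depend on $K$ or on the state.

**The basic drift formula.** The birth of a child with trait $x'$ changes $p$ by $(\delta_{x'}-p)/(N+1)$. The death of $x_i$ changes it by $-(\delta_{x_i}-p)/(N-1)$. Hence
$$\mathcal L\langle w\rangle=\operatorname{Cov}(\phi,w)+\langle\mathcal Aw\rangle,\tag{2.3}$$
where
$$\phi(x)=\frac N{N+1}b(x)-\frac N{N-1}\Big(d(x)+\frac1K\sum_j\alpha(x,x_j)\Big),$$
$$\mathcal Aw(x)=\frac N{N+1}u\mu(x)b(x)\int\big(w(x+\sigma h)-w(x)\big)\,m(x,dh).$$

As $\delta\to0$ and $K\to\infty$, all individual birth and death rates become uniformly close to $b(\bar x)$, and $\phi'$ becomes uniformly close to $g(\bar x)$ near $\bar x$. We fix $\delta\le1$ so small that these rates, and $\phi'$ on the convex hull of the traits, lie in $[c,C]$.

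For nondecreasing $w$, the formula $\operatorname{Cov}(\phi,w)=\frac12\iint(\phi(x)-\phi(x'))(w(x)-w(x'))\,dp\,dp$ gives
$$0\le(\min\phi')\operatorname{Cov}(x,w)\le\operatorname{Cov}(\phi,w)\le(\max\phi')\operatorname{Cov}(x,w),\tag{2.4}$$
with the extrema taken over that convex hull.

The compensator of $\bar x$ is
$$\hat x_t=\bar x_0+\int_0^t\operatorname{Cov}(\phi,x)\,ds.$$
It is continuous and increases at rate at least $cV$. Moreover $\mathcal Q\bar x\le C(V+u\sigma^2)/K$. Since $\bar x$ is bounded up to $\zeta$, Dynkin's formula and Doob's inequality give
$$\mathbf E\int_0^\zeta V\,dt\le C,\qquad\mathbf E\sup_{t\le\zeta}|\bar x_t-\hat x_t|^2\le C/K.\tag{2.5}$$

## 3. A priori estimates

### 3.1 The cumulant generating function

For $k\in\mathbb R$ put
$$\Lambda(k)=\log\langle e^{kx}\rangle,\qquad w_k=e^{kx-\Lambda(k)},$$
$$R(k)=\operatorname{Cov}(x,w_k)=\Lambda'(k)-\bar x,\qquad S(k)=\operatorname{Var}(w_k).$$
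A jump changes $\Lambda(k)$ by $\log(1+z)$. Here $z=(w_k(x')-1)/(N+1)$ for a birth and $z=(1-w_k(x_i))/(N-1)$ for a death. With $\ell(z)=z-\log(1+z)\ge0$, formula (2.3) gives
$$\mathcal L\Lambda(k)=\operatorname{Cov}(\phi,w_k)+\frac\lambda{\mathcal T}\big\langle w_kH_K(\cdot,k/\lambda)\big\rangle-\Gamma(k),\qquad\Gamma(k):=\sum_{\rm jumps}\ell(z),\tag{3.1}$$
where
$$H_K(x,a)=\frac N{N+1}\mu(x)b(x)\int\frac{e^{a\rho_Kh}-1}{\rho_K^2}\,m(x,dh).$$
Because $m$ is centred, $H_K\to H$ and $H_K'\to H'$ locally uniformly.

Deaths have $z\le1$, and therefore $\ell(z)\ge z^2/4$. Every jump of $\Lambda(k)$ has size at most $|k|(\delta+\sigma)$, because $\Lambda(k)/k$ lies in the convex hull of the traits. Finally, $y^2\le(2+|y|)(e^y-1-y)$ for all real $y$. These facts give, for all $k$,
$$\Gamma(k)\ge cS(k)/K,\qquad\mathcal Q\Lambda(k)\le\big(2+|k|(\delta+\sigma)\big)\Gamma(k).\tag{3.2}$$

### 3.2 The lead of the fittest individuals

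**Lemma 4.** *There is a function $W\ge0$ of the state such that $\mathbf E\int_0^\zeta W\,dt\le C\lambda$ and, for all $k\ge0$,*
$$R(k)\le CW+C\sqrt{WS(k)/K}.$$

*Proof.* In the setting of Theorem 2, take $W=KV$ and use (2.5) and Cauchy–Schwarz.

In the setting of Theorem 1, put
$$\kappa=K/\Theta=e^LL^{2/3},\qquad F(q)=\log(1+\kappa q),\qquad Q(y)=p((y,\infty)).$$
Let $y_0=\min I-2$, order the traits as $x_{(1)}\ge\dots\ge x_{(N)}$, and set
$$G=\int_{y_0}^\infty F(Q(y))\,dy=\sum_j(x_{(j)}-y_0)\big[F(\tfrac jN)-F(\tfrac{j-1}N)\big].$$
Then $0\le G\le CL$ up to time $\zeta$.

The weights in the sum decrease with $j$. By the rearrangement inequality, $G$ is a maximum of affine functions of $(x_1,\dots,x_N)$, so it is convex. By Jensen's inequality, the centred displacement of a mutant child can only increase the expectation of $G$. We may therefore ignore mutations when bounding $\mathcal LG$ from below.

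Without mutations, $Q(y)$ has drift $\operatorname{Cov}(\phi,\mathbf 1_{x>y})$, its jumps have size at most $C/K$, and $\mathcal QQ(y)\le CQ(1-Q)/K$. Let $x_*$ be a median of $p$. Then
$$\operatorname{Cov}(x,\mathbf 1_{x>y})=\iint_{x>y\ge x'}(x-x')\,dp\,dp\ge\tfrac12Q(1-Q)|y-x_*|.$$
To see this, restrict the integral to $x'\le x_*$ when $y\ge x_*$, and to $x\ge x_*$ when $y<x_*$.

Put
$$\omega(y)=F'(Q)Q(1-Q)\in[0,1],\qquad J=\int\omega(y)|y-x_*|\,dy.$$
We use (2.4), the bound $F'/K\le1/\Theta\to0$, and $\log(1+z)\ge z-z^2$ for $|z|\le\frac12$. They give
$$\mathcal LG\ge\int\omega(y)\big(c|y-x_*|-C/\Theta\big)\,dy\ge\frac c2J-\frac{C'}{\Theta^2}.$$
Since $\mathcal T/\Theta^2=L$, it follows that $\mathbf E\int_0^\zeta J\le CL$. Thus $W=\Theta^{-1}+\Theta J$ satisfies $\mathbf E\int_0^\zeta W\le C\lambda$.

For $y<x_*$ we have $\omega\ge(1-Q)/2$, so $\langle(x_*-x)_+^2\rangle\le4J$. For $y\ge x_*$ we have $\omega\ge\frac14\min(1,\kappa Q)$. If $y\ge x_*$ and $\kappa Q(y)>1$, this gives $J\ge(y-x_*)^2/8$. Hence $\kappa Q\le1$ beyond $x_*+3\sqrt J$, and
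$$\kappa\big\langle(x-x_*-3\sqrt J)_+^2\big\rangle\le8J.$$
Now split $x-x_*$ into $\min(x-x_*,3\sqrt J)$ and $(x-x_*-3\sqrt J)_+$. The covariance of the first part with $w_k$ is at most $5\sqrt J$. That of the second is at most $\sqrt{8JS(k)/\kappa}$. Since $\sqrt J\le W$ and $J/\kappa\le W/K$, the lemma follows. ∎

For $k<0$ we have $\operatorname{Cov}(\phi,w_k)\le-c|R(k)|$ by (2.4). Together with Lemma 4, this shows that for every $\epsilon>0$ and all real $k$,
$$\operatorname{Cov}(\phi,w_k)\le C_\epsilon W+\epsilon S(k)/K.\tag{3.3}$$
Apply Dynkin's formula to (3.1), using $|\Lambda(k)|\le C|k|$. For $k\ge0$, absorb the last term of (3.3) into $\Gamma$ by (3.2), and then bound $R$ by Lemma 4. For each fixed $A$ we obtain
$$\mathbf E\int_0^\zeta\big(\Gamma(k)+|R(k)|+S(k)/K\big)\,dt\le C_A\lambda\qquad(|k|\le A\lambda).\tag{3.4}$$

### 3.3 Concentration

**Proposition 5.** $\sup_{t\le\zeta}(\Delta_t+|Y_t|)\to0$ *in probability.*

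*Proof.* For $k>0$,
$$k\Delta-2\log N\le\Lambda(k)+\Lambda(-k)\le k\big(R(k)-R(-k)\big)\le k\Delta.\tag{3.5}$$
Taking $k=\lambda$ and using (3.4) and (2.1), we get $\mathbf E\int_0^\zeta\Delta\,dt=o(\mathcal T)$.

To turn this into a uniform bound, note that $\sqrt{1+z}-1\le z/2-(z^2/12)\mathbf 1_{z\le1}$. With (3.3), this gives
$$\mathcal Le^{\Lambda(k)/2}\le\big(CW+C_A\lambda/\mathcal T\big)e^{\Lambda(k)/2}\qquad(k=\pm A\lambda),$$
where $C$ does not depend on $A$. Let $\tau\le\zeta$ be a stopping time. By the maximal inequality for nonnegative supermartingales and (3.5), with probability at least $1-2/K$,
$$\Delta_t\le\Delta_\tau+\frac C{A\lambda}\int_0^\zeta W\,ds+C_A\frac{t-\tau}{\mathcal T}+o(1)\qquad\text{for all }t\in[\tau,\zeta].$$

Apply this to the finitely many times $\tau_j=\zeta\wedge\inf\{t\ge j\eta\mathcal T:\Delta_t\le\epsilon\}$, $0\le j\le T/\eta$. For large $K$, $\tau_0=0$. W.h.p. $\int_0^\zeta\Delta<\epsilon\eta\mathcal T$. On that event every $t\le\zeta$ lies in an interval $[\tau_j,\tau_j+2\eta\mathcal T]$ with $\Delta_{\tau_j}\le\epsilon$. So w.h.p.
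$$\sup_{t\le\zeta}\Delta_t\le\epsilon+\frac C{A\lambda}\int_0^\zeta W\,ds+2C_A\eta+o(1).$$
The second term has expectation at most $C/A$. Taking $A$ large and then $\eta,\epsilon$ small proves the claim for $\Delta$.

Now fix $\epsilon\in(0,1)$ and stop also when $\Delta>\epsilon$. Before that time the total jump rate is $O(K)$, the jumps of $\bar x$ are $O(\epsilon/K)$, and the jumps of $Y$ are $O(1/K)$. Hence
$$\mathcal LY=-\frac NK\alpha(\bar x,\bar x)Y+O(\epsilon).$$
By Taylor's formula,
$$\mathcal L\cosh(\epsilon KY)\le\epsilon K\big(-cY\sinh(\epsilon KY)+C\epsilon\cosh(\epsilon KY)\big)\le CKe^{C_1\epsilon^2K}.$$
The last step holds because the middle expression is negative when $|Y|\ge C_1\epsilon$, for a suitable constant $C_1$. So the probability that $|Y|$ reaches $(C_1+1)\epsilon$ by the stopping time is at most $CK\mathcal Te^{-\epsilon^2K}$. This tends to zero by (2.1). ∎

## 4. A balance equation, and reduction to local speeds

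By Proposition 5, we can replace $\delta$ by a sequence $\delta_K\to0$ decreasing so slowly that, w.h.p., either $\zeta=T\mathcal T$ or $\bar x_\zeta\notin I$. We do so from now on. The estimates above remain valid. In admissible states, all individual birth and death rates are now $b(\bar x)+o(1)$, and $\phi'=g(\bar x)+o(1)$ within distance $o(1)$ of $\bar x$.

Define
$$\Gamma_0(k)=b(\bar x)N\langle\Xi(w_k)\rangle,\qquad\Xi(w)=\ell\Big(\frac{w-1}{N+1}\Big)+\ell\Big(\frac{1-w}{N-1}\Big).$$

**Lemma 6.**

*(i) $\Gamma_0$ is nondecreasing on $[0,\infty)$.*

*(ii) $\Gamma_0(k)\ge b(\bar x)N(N+1)^{-2}S(k)$.*

*(iii) For $t\le\zeta$ and $a\ge0$,*
$$a(\hat x_t-\hat x_0)=\int_0^t\Big[\frac{H(\bar x,a)}{\mathcal T}+\frac{g(\bar x)R(a\lambda)-\Gamma_0(a\lambda)}\lambda\Big]ds+\mathcal E_t(a),\tag{4.1}$$
*where $\sup_{0\le a\le A}\mathbf E\sup_{t\le\zeta}|\mathcal E_t(a)|\to0$ for every $A$.*

*Proof.* (i) We have $\partial_k\langle\Xi(w_k)\rangle=\langle w_k\Xi'(w_k)(x-\Lambda'(k))\rangle$. This is the covariance of $\Xi'(w_k)$ and $x$ under the probability measure $w_kp$. Since $\Xi$ is convex and $k\ge0$, both functions are nondecreasing in $x$, so the covariance is nonnegative.

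(ii) With $z=(w-1)/(N+1)$, we have $\Xi(w)\ge\ell(z)+\ell(-z)=-\log(1-z^2)\ge z^2$.

(iii) Let $k=a\lambda$. A mutation changes the value of $z$ at a birth from parent $x_i$ by $w_k(x_i)(e^{k\sigma h}-1)/(N+1)$. On $[-\frac12,\infty)$ we have $|\ell'(z)|\le2|z|$ and $0\le\ell''\le4$. As $m$ is centred, the mean change in $\ell(z)$ is at most $C_A(k\sigma)^2(1+w_k(x_i)^2)/N^2$ in absolute value. Summing over parents, mutations change $\Gamma(k)$ by at most $C_A(\lambda/\mathcal T)(2+S(k))/K$. By (ii) and (2.1),
$$\Gamma(k)=(1+o(1))\Gamma_0(k)+o(\lambda/\mathcal T).$$
Also $\operatorname{Cov}(\phi,w_k)=(g(\bar x)+o(1))R(k)$ by (2.4), and $\langle w_kH_K(\cdot,a)\rangle=H(\bar x,a)+o(1)$.

Integrate (3.1) and divide by $\lambda$. By (3.4), these three replacements cost $o(1)$ in expectation. By (3.2) and (3.4), the martingale has expected bracket at most $C_A(\lambda^{-1}+\delta_K+\sigma)\to0$. Finally, $|\Lambda(a\lambda)/\lambda-a\bar x|\le a(\delta_K+\sigma)$ up to time $\zeta$, and (2.5) allows us to replace $\bar x$ by $\hat x$. ∎

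For an open interval $O$, call $[t_1,t_2]\subset[0,\zeta]$ an *$O$-interval* if $\bar x_t\in O$ for all $t\in[t_1,t_2)$. Consider two statements about a speed $v$.

**(U)** For every $y\in I$ and $v'>v(y)$, there is an open interval $O\ni y$ such that, uniformly over $O$-intervals,
$$\hat x_{t_2}-\hat x_{t_1}\le v'(t_2-t_1)/\mathcal T+o_P(1).$$

**(L)** The same holds for $v'<v(y)$, with the inequality reversed.

**Lemma 7.** *If (U) and (L) hold, the population follows $\dot x=v(x)$ on the time scale $\mathcal T$.*

*Proof.* Put $\Upsilon(x)=\int_{x_0}^xdz/v(z)$, so that $\Upsilon(\mathbf x(t))=t$. Fix a small $\epsilon$. Cover $I$ by finitely many intervals $O\ni y$ on which $|v/v(y)-1|\le\epsilon$ and on which (U) and (L) hold with $v'=(1\pm\epsilon)v(y)$. Choose $\eta$ so that the $3\eta$-neighbourhood of each point of $I$ lies in one of them.

Cut $[0,\zeta]$ each time $\hat x$ has advanced by $\eta$. By (2.5), w.h.p. there are at most $C/\eta$ pieces, and on each piece $\bar x$ and $\hat x$ stay in a single $O$. Summing over the pieces gives
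$$\sup_{t\le\zeta}|\Upsilon(\hat x_t)-t/\mathcal T|\le C\epsilon+o_P(1).$$
Hence $\sup_{t\le\zeta}|\bar x_t-\mathbf x(t/\mathcal T)|\to0$ in probability. In particular $\bar x_\zeta\in I$ w.h.p., so $\zeta=T\mathcal T$ w.h.p. Proposition 5 completes the proof. ∎

## 5. Theorem 1: the upper bound

Fix $a>0$ and put $k=a\lambda$. Apply to (4.1) the linear functional
$$f\mapsto af(a)-\int_0^af(s)\,ds.$$
It maps the identity function to $a^2/2$, and it maps $H(\bar x,\cdot)$ to $\int_0^asH'(\bar x,s)\,ds$. By Lemma 6(i), it maps $s\mapsto\Gamma_0(s\lambda)$ to a nonnegative number. By Lemma 6(iii), the error term remains $o_P(1)$ uniformly in time. Finally, it maps $s\mapsto R(s\lambda)$ to
$$\frac{k\Lambda'(k)-\Lambda(k)}\lambda=\frac{\langle w_k\log w_k\rangle}\lambda.$$

By Jensen's inequality, with $\kappa=KL/\lambda$ as in Lemma 4,
$$\langle w_k\log w_k\rangle\le\log(1+S(k))\le\log\kappa+\frac{1+S(k)}\kappa.$$
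Since $\lambda^2=L\mathcal T$ and $\log\kappa\sim L$, we have $\lambda^{-2}\log\kappa\sim1/\mathcal T$. By (3.4),
$$\mathbf E\int_0^\zeta\frac{1+S(k)}{\kappa\lambda^2}\,dt\le\frac{C_a}L\to0.$$
Therefore, uniformly in $t_1\le t_2\le\zeta$,
$$\frac{a^2}2(\hat x_{t_2}-\hat x_{t_1})\le\frac1{\mathcal T}\int_{t_1}^{t_2}\Big(g(\bar x)+\int_0^asH'(\bar x,s)\,ds\Big)dt+o_P(1).$$
Choosing $a$ nearly optimal in (1.1) at the point $y$ proves (U) for $v_\rho$.

## 6. Theorem 1: the lower bound

Fix $y\in I$ and $0<v'<v_\rho(y)$. In this section $g=g(y)$ and $H=H(y,\cdot)$. We use the rescaled trait $\xi=\Theta x$ and the rescaled time $s=t/\lambda$, and put
$$X(s)=\Theta\bar x_{\lambda s},\qquad\hat X(s)=\Theta\hat x_{\lambda s},\qquad\Sigma(s)=\Theta\sqrt{V_{\lambda s}}.$$
Drifts and brackets are now per unit of $s$.

Define $\eta\in(0,\frac14)$ by $v'/v_\rho(y)=1-4\eta$, and let
$$\Psi(a)=\frac1g\Big(\frac{v'a^2}2-\int_0^aa'H'(a')\,da'\Big).$$
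The integral is nonnegative, so (1.1) gives $\Psi\le1-4\eta$ on $[0,\infty)$. Also $\Psi(a)\to-\infty$ as $a\to\infty$. Fix $\tau>0$ with $\Psi(g\tau)\le-1$, and put $r=\eta/(4g\tau)$.

An *$O$-state* is an admissible state with $\bar x\in O$. The next lemma says that the mean cannot fall onto a line of slope $v'$ from above.

**Lemma 8.** *There is an open interval $O\ni y$ such that the following event $E$ has probability tending to zero, uniformly in the initial state and in $\xi^*\in\mathbb R$:*

* *for all $s\in[0,\tau]$, the state is an $O$-state and*
$$\xi^*-v'(\tau-s)-r\le X(s)\le\xi^*+r;\tag{6.1}$$
* *$X(\tau)\le\xi^*$ and $\int_0^\tau\Sigma\,ds\le1$.*

The idea is to trace the ancestors of the bulk backwards from time $\tau$. On $E$ their frequency would stay well above $e^{-L}$, the level at which genetic drift matters, and would eventually exceed $1$.

*Proof.* Let $\epsilon>0$ be small and put $\iota=\epsilon^2$. In this proof, constants may depend on $v',\tau,r$ but not on $\epsilon$, and $K$ is large depending on $\epsilon$. Choose $O$ so that, in every $O$-state,
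$$|\phi'(x)-g|\le\iota,\qquad|H_K(x,a)-H(a)|\le\iota,\qquad|H_K'(x,a)-H'(a)|\le\iota$$
whenever $|x-\bar x|\le\delta_K+\Theta^{-1/2}$ and $|a|\le g\tau+1$.

**Step 1: a moving frame.** Define the deterministic functions
$$a=g(\tau-s),\qquad a_+=(g+\iota)(\tau-s)+\iota,\qquad a_-=(g-\iota)(\tau-s)-\epsilon.$$
Define $\beta$ by $\beta(\tau)=\xi^*+3r$ and $\dot\beta=H'(a_+)+\iota$. Then
$$\beta(s)=\xi^*+3r-H(a)/g+O(\iota).$$
Put $z=\xi-\beta(s)$, and write
$$\lambda\big(\phi(x)-\langle\phi\rangle\big)=L\big(P+\psi(z)\big),\qquad P=\Theta\big(\phi(\beta/\Theta)-\langle\phi\rangle\big).$$
In an $O$-state satisfying (6.1) we have $|\beta-X|\le C$. Consequently $|P-g(\beta-X)|\le\iota(C+\Sigma)$, and
$$(g+\iota)z\le\psi(z)\le(g-\iota)z\quad\text{for every individual with }z\le0.\tag{6.2}$$

Let $\pi=P+H(a)-aH'(a)$. On $E$,
$$-C(1+\Sigma)\le\pi\le v'a-aH'(a)+4gr+C\iota(1+\Sigma).$$
Thus $\int_s^\tau\pi\le\Psi(g(\tau-s))+\eta+C\iota$. For small $\epsilon$ it follows that, on $E$,
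$$\int_s^\tau\pi\le1-2\eta\quad\text{for all }s\in[0,\tau],\qquad-C\le\int_0^\tau\pi\le-\tfrac12.$$
So $E$ is covered by the finitely many events
$$E_q=E\cap\Big\{\Big|\int_0^\tau\pi-q\Big|\le\iota\Big\},\qquad q\in\iota\mathbb Z\cap[-C,0].$$

Fix $q$ and define the adapted process $\Pi(s)=q-\int_0^s\pi$. Let $\tau_0$ be the minimum of $\tau$ and the first time at which the state is not an $O$-state, or (6.1) fails, or $\Pi\ge1-\eta$. On $E_q$ we have $\tau_0=\tau$ and $|\Pi(\tau)|\le\iota$. All processes below are stopped at $\tau_0$.

**Step 2: test functions.** Let $\chi\ge0$ be $C^1$ and vanish on $[0,\infty)$, and put $w=e^{La_\pm z}\chi(z)$. A mutation moves $z$ by $\rho_Kh/L$, and $\lambda u=L/\rho_K^2$. Hence
$$\lambda\mathcal Aw=LH_Kw+e^{La_\pm z}H_K'\chi'+\mathcal R,\tag{6.3}$$
where $H_K$ and $H_K'$ are evaluated at $(x,a_\pm)$, and
$$\mathcal R=e^{La_\pm z}\frac{N\mu bL}{(N+1)\rho_K^2}\int e^{a_\pm\rho_Kh}\Big[\chi\big(z+\tfrac{\rho_Kh}L\big)-\chi(z)-\tfrac{\rho_Kh}L\chi'(z)\Big]m(x,dh).$$
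Adding the time derivative of $w$ to (2.3), we find that $\langle w\rangle$ has drift
$$\Big\langle L\big[P+H_K-a_\pm\dot\beta+\psi(z)-(g\pm\iota)z\big]w+e^{La_\pm z}(H_K'-\dot\beta)\chi'+\mathcal R\Big\rangle.\tag{6.4}$$

**Step 3: there cannot be too much mass behind $\beta$.** Take $a_+$ and $\chi(z)=\min(z,0)^2$, and call the test function $w_+$. Since $a_+\ge\iota$, we have $0\le w_+\le1$ for large $K$. Put $Z_+=e^{L\Pi}\langle w_+\rangle$.

This $\chi$ is convex and nonincreasing, and $0\le H_K'\le\dot\beta$. Thus $\mathcal R\ge0$. By (6.2) and (6.4), the drift of $\langle w_+\rangle$ is at least
$$L(\pi-C\iota)\langle w_+\rangle+\langle\mathcal R\rangle.$$
By (6.3), $\lambda\mathcal Aw_+\le CLw_++\mathcal R$. We also have $(w_+(x')-\langle w_+\rangle)^2\le w_+(x')+\langle w_+\rangle$ for every $x'$, and $L\le\lambda$. So the bracket of $\langle w_+\rangle$ grows at rate at most
$$\frac CK\big(\lambda\langle w_+\rangle+\langle\mathcal R\rangle\big).$$

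While $Z_+\ge1$ we have $\langle w_+\rangle\ge e^{-L(1-\eta)}$. By (2.2),
$$\frac\lambda{K\langle w_+\rangle}\le L^{1/3}e^{-\eta L}\to0.$$
In particular, the relative jumps $j$ of $\langle w_+\rangle$ satisfy $|j|\le\frac12$, so $(1+j)^{-1}\le1-j+2j^2$. Therefore, while $Z_+\ge1$, the drift of $1/Z_+$ is at most
$$\frac1{Z_+}\Big[CL\iota-\frac{\langle\mathcal R\rangle}{\langle w_+\rangle}+\frac C{K\langle w_+\rangle}\Big(\lambda+\frac{\langle\mathcal R\rangle}{\langle w_+\rangle}\Big)\Big]\le\frac{C_0L\iota}{Z_+}.$$

Let $\tau_1$ be the first time at which $Z_+\ge e^{(C_0\tau+2)L\iota}$. On $E_q$ we have $Z_+(\tau)\le e^{L\iota}$. Apply optional stopping to $e^{-C_0L\iota s}/Z_+$, between $\tau_1$ and the next time that $Z_+\le e^{L\iota}$. This gives
$$\mathbf P(E_q,\ \tau_1\le\tau)\le e^{-L\iota}.\tag{6.5}$$

**Step 4: the bulk at time $\tau$ has too few possible ancestors.** Take $a_-$ and a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,-2r]$ and to $0$ on $[-r,\infty)$. Call the test function $w_-$, and put $Z_-=e^{L\Pi}\langle w_-\rangle$. By Taylor's formula and $\iota=\epsilon^2$,
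$$H_K(x,a_-)-a_-\dot\beta\le H(a-\epsilon)-(a-\epsilon)H'(a)+C\iota\le H(a)-aH'(a)+C'\iota.$$

The last two terms in (6.4) vanish unless $-2r-\rho_K/L\le z\le-r+\rho_K/L$. In that strip they are bounded by
$$Ce^{La_-z}\le e^{L(2r\epsilon+C\iota)}w_+,$$
because $a_+-a_-\le\epsilon+C\iota$. Using (6.2), the drift of $Z_-$ is therefore at most
$$CL\iota Z_-+e^{L(2r\epsilon+C\iota)}Z_+.$$
Also $Z_-(0)\le1$, since $q\le0$ and $a_-(0)>0$. Hence
$$\mathbf E\,Z_-(\tau_0\wedge\tau_1)\le e^{L(2r\epsilon+C\iota)}.$$

At time $\tau$ we have $w_-\ge e^{-L\epsilon z}-e^{2Lr\epsilon}$ for every $z$. On $E_q$ we have $\langle z\rangle\le-3r$ at that time. Jensen's inequality then gives $Z_-(\tau)\ge\frac12e^{L(3r\epsilon-\iota)}$ on $E_q$. By Markov's inequality,
$$\mathbf P(E_q,\ \tau_1>\tau)\le2e^{-L(r\epsilon-C\epsilon^2)}.$$
This tends to zero if $\epsilon$ is small enough. Together with (6.5), it proves the lemma. ∎

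**Proof of (L).** Take $O$ from Lemma 8. Let $s_*$ be a large multiple of $\tau$, and divide rescaled time into blocks of length $s_*$. Call a block *bad* if the state is an $O$-state throughout it and $\hat X$ increases over it by less than $v'(s_*-\tau)-2r$.

We claim that the probability that a given block is bad tends to zero, uniformly over blocks. By the Markov property it suffices to consider $[0,s_*]$, with an arbitrary initial $O$-state.

By the estimates preceding (2.5), $d\hat X/ds\ge cL\Sigma^2$, and the bracket of $X-\hat X$ grows at rate at most $C(\lambda/K)(\Sigma^2+1)$. Stop when the state ceases to be an $O$-state or $\hat X$ has increased by $v's_*$. Neither happens in a bad block. Until this time $\int\Sigma^2\le Cs_*/L$, so $\int\Sigma\le1$ for large $K$. By Doob's inequality, w.h.p. $X-\hat X$ stays within $r/4$ of its initial value.

Consider a bad block on which this holds. Then
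$$X(s')\ge X(s)-r/2\qquad\text{for }s\le s'.\tag{6.6}$$
Put $l(s)=X(0)+v'(s-\tau)-r$. Then $X>l$ on $[0,\tau]$, while $X(s_*)\le l(s_*)$. Take a time grid whose mesh divides $\tau$ and is at most $r/(2v')$. Let $\theta>\tau$ be the first grid time with $X(\theta)\le l(\theta)$. Applying (6.6) from the preceding grid time and up to $\theta$, we get
$$l(s)-r\le X(s)\le l(\theta)+r\qquad\text{for all }s\le\theta.$$
So the event of Lemma 8 occurs on $[\theta-\tau,\theta]$ with $\xi^*=l(\theta)$. There are finitely many grid times, and for each of them $\xi^*$ is known at time $0$. The claim follows from Lemma 8 and the Markov property.

The number of bad blocks before rescaled time $T\Theta$ is therefore $o_P(\Theta)$. Since $\hat x$ is nondecreasing and $\lambda\Theta=\mathcal T$, we get, uniformly over $O$-intervals,
$$\hat x_{t_2}-\hat x_{t_1}\ge\frac{v'(s_*-\tau)-2r}{s_*}\cdot\frac{t_2-t_1}{\mathcal T}-o_P(1).$$
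Taking $v'$ close to $v_\rho(y)$, and then $s_*$ large, proves (L).

Lemma 7 now gives Theorem 1. For $\rho=0$, (1.1) becomes
$$\inf_{a>0}\Big(\frac{2g}{a^2}+\frac{4Da}3\Big)=(24D^2g)^{1/3}.\qquad∎$$

## 7. Proof of Theorem 2 and Corollary 3

Now $\lambda=K$. Let $v=Dg\bar n/b$, which is the speed in (CE).

### 7.1 Upper bound

This step applies in both cases (a) and (b). Fix $y\in I$, and evaluate $b,g,\bar n,D$ at $y$. Put
$$a=\frac{g\bar n}{2b},\qquad k=aK,\qquad\Omega=\operatorname{Var}(w_k-\log w_k)=S(k)-2kR(k)+k^2V.$$
Then
$$gR(k)-\frac b{K\bar n}S(k)=\frac b{K\bar n}(k^2V-\Omega).$$
Since $S(k)\le2\Omega+2k^2V$ and $R(k)\le\sqrt{VS(k)}$, we also have $R(k)+S(k)/K\le C(KV+\Omega/K)$.

Let $\epsilon>0$. By Lemma 6(ii), for $\bar x$ in a small enough interval $O\ni y$,
$$\frac{g(\bar x)R(k)-\Gamma_0(k)}K\le\frac a2gV-\frac b{\bar n}\frac\Omega{K^2}+\epsilon\Big(V+\frac\Omega{K^2}\Big).$$
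Insert this in (4.1), and use $d\hat x=(g(\bar x)+o(1))V\,dt$ and $2Da=v(y)$. For small $\epsilon$ and $O$ we obtain, uniformly over $O$-intervals,
$$\hat x_{t_2}-\hat x_{t_1}\le(1+C\epsilon)v(y)\frac{t_2-t_1}{\mathcal T}-\frac c{K^2}\int_{t_1}^{t_2}\Omega\,dt+o_P(1).\tag{7.1}$$
The constants $c,C$ do not depend on $y$ or $\epsilon$. In particular (U) holds.

### 7.2 A Fourier estimate

Let $\hat p=\hat p(k)=\langle e^{ikx}\rangle$, where now $k$ is any sequence with $k\sigma\to0$. Then
$$1-|\hat p|^2=\langle|e^{ikx}-\hat p|^2\rangle\le k^2V,\qquad\mathcal Ae^{ikx}=-u\sigma^2k^2\big(D(\bar x)+o(1)\big)e^{ikx}.$$
Summing the squared jumps gives
$$\mathcal Q\hat p\le\frac{2b(\bar x)+o(1)}{K\bar n(\bar x)}(1-|\hat p|^2)+\frac{Cu\sigma^2k^2}K.$$
We have $\mathcal L|\hat p|^2=2\operatorname{Re}(\overline{\hat p}\,\mathcal L\hat p)+\mathcal Q\hat p$. By (2.3) and Cauchy–Schwarz,
$$\mathcal L|\hat p|^2\le C\sqrt{V(1-|\hat p|^2)}+\frac{2b(\bar x)+o(1)}{K\bar n(\bar x)}(1-|\hat p|^2)-2u\sigma^2k^2\big(D(\bar x)|\hat p|^2-o(1)\big).\tag{7.2}$$

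### 7.3 Proof of (a)

Here $K\sigma\to0$ and $K^2/\mathcal T=K^3u\sigma^2\to0$. So we can choose $k$ with
$$K\ll k\ll\min\big(1/\sigma,\sqrt{\mathcal T}\big).$$
Then (7.2) gives
$$\frac K{k^2}\mathcal L|\hat p|^2\le\Big(\frac{2b(\bar x)}{\bar n(\bar x)}+o(1)\Big)V-\frac{2D(\bar x)-o(1)}{\mathcal T}.$$
The process $Kk^{-2}|\hat p|^2$ is bounded by $K/k^2\to0$. By (2.5) and $\mathcal Q|\hat p|^2\le4\mathcal Q\hat p$, its martingale part has expected bracket at most $CK/k^2\to0$. Hence, uniformly in $t_1\le t_2\le\zeta$,
$$\int_{t_1}^{t_2}\frac{b(\bar x)}{\bar n(\bar x)}V\,dt\ge\frac1{\mathcal T}\int_{t_1}^{t_2}D(\bar x)\,dt-o_P(1).$$
Since $d\hat x=(g(\bar x)+o(1))V\,dt$, this proves (L). Lemma 7 gives (a).

### 7.4 Proof of (b)

Here $\mathcal T\asymp K^2$. Fix $A\ge1$. Call a state *clumped* if
$$(p\otimes p)\big(|x-x'|\le1/(AK)\big)\ge1/16.$$

*Clumped states are infrequent.* Take $k=\theta K$ in (7.2), with $1\le\theta\le A$. Multiply by $K$ and apply Dynkin's formula. By (2.5), $K\,\mathbf E\int_0^\zeta\sqrt V\le C\mathcal T$. Hence, uniformly in $\theta$,
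$$\mathbf E\int_0^\zeta|\hat p(\theta K)|^2\,dt\le\big(C\theta^{-2}+o(1)\big)\mathcal T,$$
with $C$ independent of $A$. The Fejér kernel satisfies
$$\frac2A\int_0^A\Big(1-\frac\theta A\Big)\cos(\theta Kx)\,d\theta\ge\tfrac12\mathbf 1_{|x|\le1/(AK)}.$$
It follows that the expected time spent in clumped states before $\zeta$ is at most $(C/A+o(1))\mathcal T$. Fix $A$ so that this is at most $T\mathcal T/2$ for large $K$.

*States that are not clumped have $\Omega\ge c_A>0$.* By Chebyshev's inequality, at least half of the mass of $p$ lies where $w_{aK}-\log w_{aK}$ is within $\sqrt{2\Omega}$ of its mean. The function $s\mapsto e^s-s$ is monotone on each half-line, and its derivative has modulus at least $\frac12\min(|s|,1)$. So, in the variable $\log w_{aK}=aKx-\Lambda(aK)$, this mass lies in two intervals whose lengths tend to zero with $\Omega$, uniformly in the state. One of them has mass at least $\frac14$. Since $a$ is bounded below for $y\in I$, a state with small enough $\Omega$ is clumped.

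Now sum (7.1) over pieces as in Lemma 7. For every small $\epsilon$,
$$\Upsilon(\hat x_\zeta)\le T+C\epsilon-\frac{c_A'}{\mathcal T}\operatorname{Leb}\{t<\zeta:\text{the state is not clumped}\}+o_P(1).$$
If the population followed (CE), then $\zeta=T\mathcal T$ w.h.p. and $\Upsilon(\hat x_\zeta)\to T$ in probability. The time spent in clumped states would then be $(T-o_P(1))\mathcal T$, contradicting the choice of $A$. This proves (b). ∎

### 7.5 Proof of Corollary 3

If $K^3\sigma^2\to0$, then $K\sigma\to0$ and Theorem 2(a) applies.

If $K^3\sigma^2\to\infty$, then $\sigma L\le\sigma\log K\to0$, so Theorem 1 applies with $\rho=0$. Its time scale is longer than that of (CE) by the factor $K/\lambda\to\infty$. Thus the trait does not move on the time scale of (CE), and (CE) fails.

In every other case, $K^3\sigma^2$ has a subsequence converging in $(0,\infty]$. Along it (CE) fails, by Theorem 2(b) or by the preceding paragraph. ∎
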